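\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{Defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{Lemma}[Defn]{Lemma}
\newtheorem{prop}[Defn]{Proposition}
\newtheorem{theorem}[Defn]{Theorem}
\newtheorem{Corollary}[Defn]{Corollary}
\newtheorem*{mainthm}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[Defn]{Remark}
\newtheorem{Example}[Defn]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CW}{\mathcal{C}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\EE}{\mathsf{E}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\fwe}{\operatorname{fwe}}
\newcommand{\cwe}{\operatorname{cwe}}
\newcommand{\Gen}{\operatorname{Gen}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\Hom}{\operatorname{Hom}}
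\newcommand{\End}{\operatorname{End}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Mat}{\operatorname{Mat}}

\title[The weight enumerator conjecture]{A proof of the weight enumerator conjecture by integrals along Lagrangian relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Weight Enumerator Conjecture of Nebe, Rains and Sloane, which is the general form of Gleason's theorem.
It says that, for every finite representation of a finite form ring, the invariants of the Clifford--Weil group are spanned by the weight enumerators of self-dual isotropic codes.
We obtain it not only over the complex numbers, but over every coefficient ring over which the group is defined and in which its order is invertible.
The proof lowers the size of the representation by integrals along spans of finite abelian groups.
An invariant killed by all these integrals is given by a M\"obius function, and a sign estimate shows that it vanishes.
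We apply the result to show that integrals along Lagrangian relations span all intertwiners of Clifford--Weil representations, and we deduce a Howe duality over arbitrary finite form rings.
As a second application, we determine the commutants of the tensor powers of the Clifford group of an arbitrary finite abelian group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our aim is to prove the Weight Enumerator Conjecture of Nebe, Rains and Sloane \cite{NRS04}, \cite[Chapter 5]{NRS06}.
In their theory a type of self-dual codes is specified by a representation $V$ of a finite form ring.
This is a finite module over a finite ring $R$, equipped with a nonsingular pairing and a family of quadratic maps.
A code of length $N$ is a submodule $C \subset V^N$.
We call it {\it Lagrangian} if it is self-dual and all the quadratic maps vanish on it.
The complete weight enumerator $\cwe(C) = \sum_{c \in C} x_{c_1} \cdots x_{c_N}$ of a Lagrangian code is fixed by a finite matrix group $\CW(V)$, {\it the Clifford--Weil group}, so that there is a map
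\begin{equation}\notag
\cwe : \{ \text{Lagrangian codes in } V^N ,\ N \geq 0 \} \longrightarrow \CC [ x_v : v \in V ]^{\CW(V)} .
\end{equation}
The conjecture asserts that the image of this map spans the ring of invariants.
Its linear version asserts the same for the characteristic functions of the Lagrangian codes in $V$ and the invariant vectors of $\CC V$.

For binary codes the assertion goes back to Gleason \cite{Gleason}, and in higher genus to Runge \cite{Runge}; see also \cite{NRS01}.
The main theorems of the monograph \cite{NRS06} establish it in two cases: when $R$ is a product of matrix rings over chain rings, and when the form ring is triangular.
To our knowledge these are the most general cases settled so far.
They leave out rings as small as $\FF_2[s,t]/(s^2,t^2)$, and more generally the group algebras of non-cyclic $p$-groups in characteristic $p$.
We remove all hypotheses on the ring.
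The following statement combines Theorems \ref{thm:linear} and \ref{thm:poly}.

\begin{mainthm}
Let $V$ be a finite representation of a finite form ring.
Then $(\CC V)^{\CW(V)}$ is spanned by the characteristic functions of the Lagrangian codes in $V$.
Moreover,
\begin{equation}\notag
k [ x_v : v \in V ]^{\CW(V)} = \operatorname{span}_k \{ \cwe (C) : C \subset V^N \text{ Lagrangian},\ N \geq 0 \}
\end{equation}
for every commutative algebra $k$ over the ring generated by $|\CW(V)|^{-1}$ and the matrix entries of $\CW(V)$.
\end{mainthm}

The case $k = \CC$ is the conjecture.
The theorem also applies to algebraically closed fields whose characteristic does not divide $|V| \cdot |\CW(V)|$.
Some restriction on the characteristic is necessary (see Example \ref{ex:modular}).

Our language of integrals comes from M.~Kim's construction of topological field theories from Brown functors \cite{KimTQFT}.
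There a span of bicommutative Hopf algebras is turned into a linear map by normalized integrals \cite{KimInt}.
These maps compose up to a scalar, which is read off from a connecting homomorphism; we use this rule in Theorem \ref{thm:full}.
We write the usual reduction maps as integrals along the spans $V \leftarrow C^\perp \to C^\perp / C$ attached to isotropic codes $C$.
These integrals are equivariant, so that the problem reduces to the invariants which they all kill.
Such an invariant is a multiple of an explicit function built from the M\"obius function of the submodule lattice.
This function lives on the socle of $V$, whatever the radical of $R$ looks like, and its signs are incompatible with a single partial Fourier transform.
This is Proposition \ref{prop:vanish}, the new step of the proof.

Several other ingredients are known.
The expansion of an invariant in isotropic codes, followed by an induction over the codes, is the strategy of \cite{NRS01,NRS06}.
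The quotient representations $C^\perp/C$ are studied in \cite{NRS06,GNR}.
For discriminant forms, M\"uller and Scheithauer \cite{MS} describe the invariants of $\mathrm{SL}_2(\ZZ)$ by lifting from such quotients.
The function that we meet is the one in the formula of Greferath and Schmidt \cite{GS} for homogeneous weights.

As a first application, we show that the integral is a full projective functor on the category of Lagrangian relations (Theorem \ref{thm:full}).
This leads to the following duality, which is part of Theorem \ref{thm:howe}.
Let $\mathrm{O}(V)$ be the automorphism group of the representation $V$.
Let $\NN(V) \subset \CC V$ be the subspace killed by the integrals attached to all nonzero isotropic codes.

\begin{mainthm}
The groups $\CW(V)$ and $\mathrm{O}(V)$ span each other's commutants on $\NN(V)$.
If $V$ is a cyclic $R$-module, then every irreducible representation of $\mathrm{O}(V)$ occurs in $\NN(V)$.
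\end{mainthm}

Over finite fields of odd characteristic and in the stable range, a correspondence of this kind is due to Gurevich and Howe \cite{GH}, and its relation to isotropic codes to Montealegre-Mora and Gross \cite{MG}.

In a second application, we describe the commutant of every tensor power of the Clifford group of a finite abelian group $A$ (Corollary \ref{cor:clifford}).
For $A = (\ZZ/p)^n$ this commutant is studied in \cite{GNW,BOZ,BELMO}, and $A = (\ZZ/d)^n$ is within the scope of \cite{NRS06}.
Here the cyclic factors of $A$ may have arbitrary orders.

The contents are arranged as follows.
Section \ref{sec:int} recalls integrals along spans in the case of finite abelian groups.
Subsections \ref{sub:form} and \ref{sub:cw} review form rings and Clifford--Weil groups, and subsection \ref{sub:red} treats the integrals attached to isotropic codes.
In subsection \ref{sub:prim} we show that primitive invariants vanish.
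We prove the conjecture for vectors in subsection \ref{sub:lin} and for polynomials in subsection \ref{sub:poly}.
Section \ref{sec:app} contains the applications.
Appendix \ref{sec:rings} collects the standard facts on finite rings that we use.

\section{Integrals along relations}
\label{sec:int}

This section specializes the integrals of \cite[Section 2]{KimTQFT} to group Hopf algebras.
For a finite abelian group $A$, we write $\CC A$ for its group algebra and $(b_a)_{a \in A}$ for the standard basis, which we declare to be orthonormal.
The coefficient of $b_a$ in a vector $f$ is denoted by $f(a)$.

\begin{Defn}
Let $\xi : A \to B$ be a homomorphism of finite abelian groups.
It induces $\xi_\ast : \CC A \to \CC B$, $b_a \mapsto b_{\xi(a)}$.
{\it The normalized integral along $\xi$} is the map
\begin{equation}\notag
\xi^! : \CC B \to \CC A , \qquad b_y \mapsto |\Ker \xi|^{-1} \sum_{\xi(a) = y} b_a .
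\end{equation}
{\it The integral along a span} $A \xleftarrow{\xi_0} L \xrightarrow{\xi_1} B$ is $(\xi_1)_\ast \circ \xi_0^! : \CC A \to \CC B$.
\end{Defn}

A {\it relation} from $A$ to $B$ is a subgroup $L \subset A \times B$, regarded as a span by the two projections.
We write $\dom L$ for its image in $A$, and put $L(0) = \{ y : (0,y) \in L \}$.
The integral along $L$ is
\begin{equation}\label{eq:int}
\int^L b_x = |L(0)|^{-1} \sum_{y : (x,y) \in L} b_y .
\end{equation}

The next proposition is Kim's composition rule in this setting.
We include the short direct proof.

\begin{prop}\label{prop:comp}
Let $L \subset A \times B$ and $L' \subset B \times D$ be relations, and let $L' \circ L \subset A \times D$ be their composite.
Let $\partial : L(0) \to B / \dom L'$ be the natural map.
Then
\begin{equation}\notag
\int^{L'} \circ \int^L = |\operatorname{Im} \partial|^{-1} \int^{L' \circ L} .
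\end{equation}
\end{prop}
\begin{proof}
Put $K = \{ y \in L(0) : (y,0) \in L' \}$.
For $(x,z) \in L' \circ L$, the elements $y$ with $(x,y) \in L$ and $(y,z) \in L'$ form a coset of $K$.
Hence the left hand side is $\int^{L' \circ L}$ multiplied by
\begin{equation}\notag
\frac{|K| \cdot |(L' \circ L)(0)|}{|L(0)| \cdot |L'(0)|} .
\end{equation}
The group $\{ (y,z) \in L' : y \in L(0) \}$ maps onto $(L' \circ L)(0)$ with kernel $K$.
It also maps onto $L(0) \cap \dom L' = \Ker \partial$ with kernel $L'(0)$.
Thus the scalar equals $|\Ker \partial| / |L(0)|$.
\end{proof}

\section{Clifford--Weil representations}

In this section we fix the objects of the conjecture, following \cite{NRS06}.
We then check that the integrals attached to isotropic codes are equivariant.
We write $\ee(t) = \exp ( 2 \pi \sqrt{-1}\, t )$ for $t \in \QQ / \ZZ$.

\subsection{Form rings and codes}
\label{sub:form}

A finite form ring in the sense of \cite{NRS06} is a quadruple $(R,M,\psi,\Phi)$.
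Once $M$ is identified with $R$ through $\psi$, it provides the following data:
\begin{itemize}
\item a finite ring $R$, an anti-automorphism $r \mapsto r^J$ and a unit $\varepsilon$, such that $\varepsilon^J r^{JJ} \varepsilon = r$ for all $r \in R$;
\item a finite abelian group $\Phi$ with maps $\Phi \times R \to \Phi$, $(\phi , r) \mapsto \phi[r]$, and $R \to \Phi$, $r \mapsto \{\!\{ r \}\!\}$, and $\lambda : \Phi \to R$.
\end{itemize}
We fix such data.
The other axioms of a form ring will not be needed.
Note that $\varepsilon^J = \varepsilon^{-1}$, so that $J^2$ is an inner automorphism.

\begin{Defn}\label{def:rep}
A {\it representation} is a finite left $R$-module $V$ with a nonsingular biadditive map $\beta : V \times V \to \QQ/\ZZ$ and a map $\phi_V : V \to \QQ/\ZZ$ for each $\phi \in \Phi$, such that
\begin{align}
& \beta (rv , w) = \beta (v , r^J w) , \qquad \beta (v,w) = \beta (w , \varepsilon v) , \label{eq:F1} \\
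& \phi[r]_V (v) = \phi_V (rv) , \qquad \{\!\{ r \}\!\}_V (v) = \beta (v , rv) , \label{eq:F2} \\
& \phi_V (v+w) - \phi_V (v) - \phi_V (w) = \beta (v , \lambda (\phi) w) . \label{eq:F3}
\end{align}
An {\it isomorphism} of representations is an $R$-linear bijection preserving $\beta$ and every $\phi_V$.
\end{Defn}

Every finite representation in the sense of \cite{NRS06} satisfies these identities.
A product $V \times V'$ of representations is a representation, with the sums of the two pairings and of the quadratic maps.
In particular $V^N$ is a representation.
Changing the signs of $\beta$ and of all $\phi_V$ gives a representation $\overline{V}$.

A {\it code} is a submodule $C \subset V$.
By \eqref{eq:F1}, its left and right annihilators coincide and form a code $C^\perp$.
Since $\beta$ is nonsingular, $|C| \cdot |C^\perp| = |V|$ and $C^{\perp\perp} = C$.

\begin{Defn}
A code $C$ is {\it isotropic} if $C \subset C^\perp$ and every $\phi_V$ vanishes on $C$.
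It is {\it Lagrangian} if it is isotropic and $C = C^\perp$.
{\it The full weight enumerator} of a code $C$ is $\fwe (C) = \sum_{c \in C} b_c \in \CC V$.
\end{Defn}

\begin{Example}
Let $G$ be a finite group and $R = V = \FF_p G$.
Put $g^J = g^{-1}$, $\varepsilon = 1$ and $\beta (v,w) = \frac{1}{p} \sum_g v_g w_g$.
Let $\Phi$ consist of the maps $v \mapsto \beta (v , rv)$.
The Lagrangian codes in $V^N$ are the self-dual $\FF_p$-linear codes of length $N|G|$ which are stable under the given free action of $G$ on the coordinates.
If $G$ is a non-cyclic $p$-group, then $R$ is local but is not a chain ring.
\end{Example}

\begin{Example}\label{ex:abelian}
Let $A = \bigoplus_i \ZZ / d_i$ with prime powers $d_i$, and put $\beta (v,w) = \sum_i v_i w_i / d_i$.
Let $R = \End (A)$, let $J$ be the adjoint for $\beta$, and let $\varepsilon = 1$.
Let $\Phi$ be the group of all {\it quadratic maps}, that is, of all $\phi : A \to \QQ/\ZZ$ such that $\phi (v+w) - \phi (v) - \phi (w)$ is biadditive.
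Every biadditive form on $A$ equals $\beta (v , rw)$ for a unique $r \in R$, so that $A$ is a representation.
For $A = \ZZ/2 \oplus \ZZ/4$ the ring $R$ is indecomposable and has two simple modules.
Hence it is not a product of matrix rings over chain rings.
\end{Example}

\subsection{The Clifford--Weil group}
\label{sub:cw}

An idempotent $\iota \in R$ is {\it symmetric} if it is equivalent to $\iota^J$ (see appendix \ref{sec:rings}).
This means that there are $x \in \iota R \iota^J$ and $y \in \iota^J R \iota$ with $xy = \iota$ and $yx = \iota^J$.

\begin{Lemma}\label{lem:pairing}
Let $\iota$ and $y$ be as above.
The pairing $(w,v) \mapsto \beta (w , yv)$ on $\iota V$ is nonsingular.
For a code $C$, the left annihilator of $\iota C$ is $\iota C^\perp$.
In particular, $|\iota V| = |\iota C| \cdot |\iota C^\perp|$.
\end{Lemma}
\begin{proof}
We have $y \iota C = yC \subset \iota^J C = yxC \subset yC$, so that $y \iota C = \iota^J C$.
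For $w \in \iota V$ we have $\beta (w , \iota^J c) = \beta (w,c)$.
Hence the left annihilator of $\iota C$ is $\iota V \cap C^\perp = \iota C^\perp$.
The case $C = V$ gives the nonsingularity, and the last claim follows.
\end{proof}

\begin{Defn}
For $r \in R^\times$, $\phi \in \Phi$ and $(\iota , y)$ as above, define operators on $\CC V$ by
\begin{align}
& m_r b_v = b_{rv} , \qquad d_\phi b_v = \ee ( \phi_V (v) ) b_v , \notag \\
& h_{\iota , y} b_v = |\iota V|^{-1/2} \sum_{w \in \iota V} \ee ( \beta (w , yv) ) \, b_{w + (1-\iota) v} . \label{eq:h}
\end{align}
{\it The Clifford--Weil group} $\CW (V)$ is the group which they generate.
\end{Defn}

By Lemma \ref{lem:pairing}, $h_{\iota,y}$ is a Fourier transform on the first factor of $V = \iota V \oplus (1-\iota) V$.
Hence all the generators are unitary.
To compare different representations, let $\Gamma$ be the free group on the symbols $m_r$, $d_\phi$, $h_{\iota,y}$.
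It acts on each $\CC V$ with image $\CW(V)$.
The formulae show that $\CC [V \times V'] = \CC V \otimes \CC V'$ as $\Gamma$-modules.
They also show that $\CC \overline{V}$ is the complex conjugate of $\CC V$, hence its dual.

\begin{Lemma}[\cite{NRS06}]
The group $\CW(V)$ is finite.
\end{Lemma}
\begin{proof}
Let $H$ be the group generated by the scalars of modulus one, the translations of $V$ and the multiplications by characters of $V$.
Each generator of $\CW(V)$ normalizes $H$; for $d_\phi$ this follows from \eqref{eq:F3}.
Only finitely many automorphisms of $H$ fix the scalars, and $H$ acts irreducibly on $\CC V$.
Hence the scalars in $\CW(V)$ form a subgroup of finite index.
The finitely many generators have finite order, since $h_{\iota,y}^2$ is a permutation matrix.
Thus the determinant takes finitely many values on $\CW(V)$, and the subgroup of scalars is finite.
\end{proof}

We put $\EE_V = |\CW(V)|^{-1} \sum_{g \in \CW(V)} g$.
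It is the orthogonal projection onto the $\Gamma$-invariant vectors.
Every $\Gamma$-equivariant map $T : \CC V \to \CC V'$ satisfies $T \EE_V = \EE_{V'} T$.

\subsection{Integrals attached to isotropic codes}
\label{sub:red}

Let $C \subset V$ be isotropic and put $V_C = C^\perp / C$.
By \eqref{eq:F3}, we have $\phi_V (v+c) = \phi_V (v)$ for $v \in C^\perp$ and $c \in C$.
Hence $V_C$ inherits the structure of a representation.
Its isotropic (resp.\ Lagrangian) codes are the quotients $D/C$ of the isotropic (resp.\ Lagrangian) codes $D \supset C$ of $V$.

\begin{Defn}
We denote by $\pi_C : \CC V \to \CC V_C$ the integral along the span $V \leftarrow C^\perp \to V_C$.
We denote by $i_C : \CC V_C \to \CC V$ the integral along the reversed span, multiplied by $|C|$.
Explicitly,
\begin{equation}\notag
\pi_C b_v = \begin{cases} b_{v+C} & (v \in C^\perp) , \\ 0 & (v \notin C^\perp) , \end{cases}
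\qquad
i_C b_{v+C} = \sum_{c \in C} b_{v+c} .
\end{equation}
\end{Defn}

The maps $\pi_C$ and $i_C$ are adjoint to each other, and
\begin{equation}\label{eq:lift}
\pi_C \circ i_C = |C| \cdot \mathrm{id} , \qquad i_C \fwe (D/C) = \fwe (D) \quad (C \subset D \subset C^\perp) .
\end{equation}

\begin{prop}[cf.\ \cite{GNR}]\label{prop:equiv}
The maps $i_C$ and $\pi_C$ are $\Gamma$-equivariant.
\end{prop}
\begin{proof}
By unitarity it suffices to treat $i_C$.
It clearly commutes with $m_r$ and $d_\phi$.
Let $v \in C^\perp$.
Since $C = \iota C \oplus (1-\iota) C$ and $y (1-\iota) = 0$, the vector $h_{\iota,y} i_C b_{v+C}$ equals
\begin{equation}\notag
|\iota V|^{-1/2} \sum_{w \in \iota V} \ee ( \beta (w,yv) ) \Big( \sum_{c_1 \in \iota C} \ee ( \beta (w , y c_1) ) \Big) \sum_{c_2 \in (1-\iota) C} b_{w + (1-\iota) v + c_2} .
\end{equation}
By Lemma \ref{lem:pairing}, the sum in parentheses is $|\iota C|$ if $w \in \iota C^\perp$ and is zero otherwise.
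The same lemma gives $|\iota C| \cdot |\iota V|^{-1/2} = |\iota V_C|^{-1/2}$, because $\iota V_C = \iota C^\perp / \iota C$.
As $yv \in C^\perp$, the value $\beta (w,yv)$ depends only on $w$ modulo $\iota C$.
Grouping the terms by cosets of $\iota C$, we obtain $i_C h_{\iota,y} b_{v+C}$.
\end{proof}

\begin{Corollary}\label{cor:lag}
For a code $C$, the vector $\fwe(C)$ is $\Gamma$-invariant if and only if $C$ is Lagrangian.
\end{Corollary}
\begin{proof}
If $C$ is Lagrangian, then $V_C = 0$, the group $\Gamma$ acts trivially on $\CC V_C$, and $\fwe (C) = i_C b_0$.
Conversely, invariance under the $d_\phi$ shows that every $\phi_V$ vanishes on $C$.
The support of $h_{1,1} \fwe (C)$ is $C^\perp$, so that invariance under $h_{1,1}$ gives $C = C^\perp$.
\end{proof}

\section{Invariants of Clifford--Weil groups}

This section contains the proof of the conjecture.
We denote by $\mu$ the M\"obius function of the lattice of codes in $V$.
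For a code $C$ we put
\begin{equation}\notag
\Gen (C) = \{ v \in V : Rv = C \} , \qquad \gamma_C = \sum_{v \in \Gen (C)} b_v .
\end{equation}
Thus $\gamma_C = 0$ if $C$ is not cyclic as an $R$-module.
M\"obius inversion of the identity $\fwe (C) = \sum_{C' \subset C} \gamma_{C'}$ gives
\begin{equation}\label{eq:mobius}
\gamma_C = \sum_{C' \subset C} \mu (C' , C) \fwe (C') .
\end{equation}

\subsection{Vanishing of primitive invariants}
\label{sub:prim}

We begin with the expansion of an invariant in isotropic codes, which is known from \cite[Chapter 5]{NRS06}.

\begin{Lemma}\label{lem:parabolic}
Let $f \in \CC V$ be $\Gamma$-invariant.
Then $f(v)$ depends only on the code $Rv$, and it is zero unless $Rv$ is isotropic.
If the coefficients of $f$ lie in a subring $\OO \subset \CC$, then $f$ is an $\OO$-linear combination of full weight enumerators of isotropic codes.
\end{Lemma}
\begin{proof}
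By invariance under the $m_r$ and Lemma \ref{lem:bass}, $f(v)$ depends only on $Rv$.
Suppose that $f(v) \neq 0$.
Invariance under the $d_\phi$ gives $\phi_V (v) = 0$ for all $\phi$.
By \eqref{eq:F1} and \eqref{eq:F2}, we get $\phi_V (rv) = \phi[r]_V (v) = 0$ and $\beta (rv , sv) = \{\!\{ r^J s \}\!\}_V (v) = 0$ for all $r,s \in R$.
Hence $Rv$ is isotropic.
It follows that $f$ is an $\OO$-linear combination of the $\gamma_C$ with $C$ isotropic.
Subcodes of isotropic codes are isotropic, so that \eqref{eq:mobius} gives the last claim.
\end{proof}

\begin{Defn}
A vector $f \in \CC V$ is {\it primitive} if $\langle f , \fwe (C) \rangle = 0$ for every nonzero isotropic code $C$.
\end{Defn}

\begin{remark}
An invariant $f$ is primitive if and only if $\pi_C f = 0$ for every nonzero isotropic $C$.
This follows from \eqref{eq:lift} and from Lemma \ref{lem:parabolic} applied to $\pi_C f$.
\end{remark}

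\begin{Lemma}\label{lem:shape}
Let $f$ be a nonzero primitive invariant.
Then $f(0) \neq 0$, and every isotropic code which is a semisimple module is cyclic.
If we normalize $f(0) = 1$, then
\begin{equation}\label{eq:shape}
f(v) = \begin{cases} \dfrac{\mu (0 , Rv)}{|\Gen (Rv)|} & (Rv \text{ is isotropic and semisimple}) , \\[2mm] 0 & (\text{otherwise}) . \end{cases}
\end{equation}
\end{Lemma}
\begin{proof}
Let $C$ be isotropic.
Pairing $f$ with \eqref{eq:mobius}, we obtain
\begin{equation}\notag
\sum_{v \in \Gen (C)} f(v) = \mu (0,C) f(0) .
\end{equation}
By Lemma \ref{lem:parabolic}, it follows that $f(v) = f(0) \mu (0,Rv) / |\Gen (Rv)|$ if $Rv$ is isotropic, and $f(v) = 0$ otherwise.
In particular $f(0) \neq 0$.
By Lemma \ref{lem:mu}, $\mu (0,C)$ is nonzero exactly when $C$ is semisimple.
This gives \eqref{eq:shape}.
It also shows that $\Gen (C)$ is nonempty for every semisimple isotropic $C$.
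\end{proof}

\begin{prop}\label{prop:vanish}
If $V \neq 0$, then every primitive $\Gamma$-invariant vector in $\CC V$ is zero.
\end{prop}
\begin{proof}
Suppose the contrary.
By Lemma \ref{lem:shape}, the vector $f$ of \eqref{eq:shape} is invariant.
Let $\iota$ be a symmetric idempotent with $\iota V \neq 0$.
We have $\langle f , h_{\iota,y} b_0 \rangle = \langle f , b_0 \rangle = 1$, and hence, by \eqref{eq:h},
\begin{equation}\label{eq:star}
\sum_{w \in \iota V} f(w) = |\iota V|^{1/2} > 1 .
\end{equation}
We shall find such an $\iota$ for which the left hand side is at most $1$.

Write $1 \in R$ as a sum of orthogonal primitive idempotents, and choose a summand $e$ with $eV \neq 0$.
Let $S$ be the simple quotient of $Re$.
If $0 \neq w \in eV$, then $Rw$ is a quotient of $Re$.
By Lemma \ref{lem:idem}, we therefore have
\begin{equation}\label{eq:simple}
0 \neq w \in eV , \quad Rw \text{ semisimple} \quad \Longrightarrow \quad Rw \cong S .
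\end{equation}

{\it Case 1: $e$ is equivalent to $e^J$.}
Take $\iota = e$.
The M\"obius function of a simple module is $-1$.
By \eqref{eq:shape} and \eqref{eq:simple}, we have $f(w) \leq 0$ for every nonzero $w \in eV$.
This contradicts \eqref{eq:star}.

{\it Case 2: $e$ is not equivalent to $e^J$.}
The idempotent $e^J$ is primitive, so that it is equivalent to a summand $e' \neq e$ of the chosen decomposition of $1$.
Since $J^2$ is inner, $(e')^J$ is equivalent to $e$.
Hence $\iota = e + e'$ is symmetric.
Let $S'$ be the simple quotient of $Re'$.
Then $S' \not\cong S$, $e^J S = 0$ and $(e')^J S' = 0$.

Let $T$ be the sum of all submodules of $V$ isomorphic to $S$.
It is generated by $eT$.
For $r \in R$ and $t_1 , t_2 \in T$ we have $\beta (r e t_1 , t_2) = \beta (t_1 , e^J r^J t_2) = 0$.
Thus $T \subset T^\perp$, and every $\phi_V$ is additive on $T$ by \eqref{eq:F3}.
Together with \eqref{eq:F2}, this shows that
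\begin{equation}\notag
U = \{ t \in T : \phi_V (t) = 0 \text{ for all } \phi \in \Phi \}
\end{equation}
is a semisimple isotropic code.
By Lemma \ref{lem:shape} it is cyclic, and so $|eU| \leq |S|$ by Lemma \ref{lem:idem}.
Define $U'$ from $S'$ in the same way.
Then the numbers
\begin{equation}\notag
a = \frac{|eU| - 1}{|S| - 1} , \qquad a' = \frac{|e'U'| - 1}{|S'| - 1}
\end{equation}
lie in the interval $[0,1]$.

Let $w \in \iota V$ satisfy $f(w) \neq 0$, and put $w_1 = ew$, $w_2 = e'w$.
The codes $Rw_1$ and $Rw_2$ are contained in $Rw$, so that they are semisimple and isotropic.
By \eqref{eq:simple} and its analogue for $e'$, we get $w_1 \in eU$ and $w_2 \in e'U'$.
We now add up the values of $f$ on $eU \oplus e'U'$.
\begin{itemize}
\item The vector $0$ contributes $1$.
\item Every nonzero $w_1 \in eU$ generates an isotropic code isomorphic to $S$, so that $f(w_1) = -1/(|S|-1)$. These vectors contribute $-a$ in total. Likewise the nonzero vectors of $e'U'$ contribute $-a'$.
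\item If $w_1$ and $w_2$ are both nonzero, then $Rw = Rw_1 \oplus Rw_2 \cong S \oplus S'$. This module has M\"obius function $1$ and has $(|S|-1)(|S'|-1)$ generators. Hence $f(w)$ is either $0$ or $1/((|S|-1)(|S'|-1))$. These vectors contribute at most $aa'$.
\end{itemize}
Therefore $\sum_{w \in \iota V} f(w) \leq (1-a)(1-a') \leq 1$, which again contradicts \eqref{eq:star}.
\end{proof}

\subsection{Invariant vectors}
\label{sub:lin}

In this subsection we turn Proposition \ref{prop:vanish} into a spanning theorem, keeping track of the coefficients.

\begin{Defn}
A subring $\OO \subset \CC$ is {\it admissible for $V$} if it contains $|V|^{-1}$ and the matrix entries of $\EE_V$.
\end{Defn}

The field $\CC$ is always admissible.
If $\OO$ is admissible for $V$ and $C$ is isotropic, then $\OO$ is admissible for $V_C$.
Indeed, $|C|$ and $|V_C|$ divide $|V|$, and $\EE_{V_C} = |C|^{-1} \pi_C \EE_V i_C$ by \eqref{eq:lift} and Proposition \ref{prop:equiv}.
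The same proposition gives
\begin{equation}\label{eq:average}
\EE_V \fwe (C) = i_C \, \EE_{V_C} b_0 .
\end{equation}

\begin{Lemma}\label{lem:old}
Let $V \neq 0$ and let $\OO$ be admissible for $V$.
Then $\EE_V b_0$ is an $\OO$-linear combination of full weight enumerators of nonzero isotropic codes.
\end{Lemma}
\begin{proof}
Let $W$ be the $\OO$-span of these enumerators.
By Lemma \ref{lem:parabolic}, we can write $\EE_V b_0 = \alpha b_0 + u$ with $\alpha \in \OO$ and $u \in W$.

Suppose first that some semisimple isotropic code $C$ is not cyclic.
Then $\gamma_C = 0$, so that $\mu (0,C) b_0 \in W$ by \eqref{eq:mobius}.
By Lemma \ref{lem:mu}, the integer $\mu (0,C)$ divides a power of $|V|$.
It is thus a unit of $\OO$.
Hence $b_0 \in W$, and the claim follows.

Suppose next that every semisimple isotropic code is cyclic.
Then \eqref{eq:shape} defines a vector $f$ such that, for every isotropic code $D$,
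\begin{equation}\notag
\langle f , \fwe (D) \rangle = \sum_{C \subset D} \mu (0,C) = \begin{cases} 1 & (D = 0) , \\ 0 & (D \neq 0) . \end{cases}
\end{equation}
Let $C \neq 0$ be isotropic.
By \eqref{eq:average}, \eqref{eq:lift} and Lemma \ref{lem:parabolic} for $V_C$, the vector $\EE_V \fwe (C)$ is a linear combination of the $\fwe (D)$ with $D \supset C$ isotropic.
Hence $\langle \EE_V f , \fwe (C) \rangle = \langle f , \EE_V \fwe (C) \rangle = 0$.
So $\EE_V f$ is a primitive invariant, and it vanishes by Proposition \ref{prop:vanish}.
We conclude that $\alpha = \langle \EE_V b_0 , f \rangle = \langle b_0 , \EE_V f \rangle = 0$.
\end{proof}

\begin{theorem}\label{thm:linear}
Let $V$ be a representation and let $\OO$ be admissible for $V$.
The $\CW(V)$-invariant vectors with coefficients in $\OO$ are exactly the $\OO$-linear combinations of the full weight enumerators of the Lagrangian codes in $V$.
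\end{theorem}
\begin{proof}
Let $I$ be the $\OO$-span of the enumerators of Lagrangian codes.
Its elements are invariant by Corollary \ref{cor:lag}.
We prove the converse by induction on $|V|$.
For $V = 0$ the zero code is Lagrangian, and there is nothing to prove.

Let $V \neq 0$ and let $C$ be a nonzero isotropic code.
The induction hypothesis applies to the invariant $\EE_{V_C} b_0$.
By \eqref{eq:average} and \eqref{eq:lift}, we get $\EE_V \fwe (C) \in I$.
Applying the projection $\EE_V$ to the expression of Lemma \ref{lem:old}, we get $\EE_V b_0 \in I$ as well.
Thus $\EE_V \fwe (C) \in I$ for every isotropic code $C$.
If $f$ is an invariant with coefficients in $\OO$, then Lemma \ref{lem:parabolic} gives $f = \EE_V f \in I$.
\end{proof}

\begin{Corollary}
Put $\Lambda = \ZZ [ 1 / ( |V| \cdot |\CW(V)| ) ]$.
For every $N$, each invariant vector of $\CC [V^N]$ with coefficients in $\Lambda$ is a $\Lambda$-linear combination of full weight enumerators of Lagrangian codes.
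\end{Corollary}
\begin{proof}
By Theorem \ref{thm:linear} for $\OO = \CC$, the image of the orthogonal projection $\EE_{V^N}$ is spanned by rational vectors.
Hence the entries of $\EE_{V^N}$ are rational.
They are also integral over $\Lambda$, because the entries of the generators of $\CW(V)$ are, and
\begin{equation}\label{eq:tensor}
\EE_{V^N} = |\CW(V)|^{-1} \sum_{g \in \CW(V)} g^{\otimes N} .
\end{equation}
So $\Lambda$ is admissible for $V^N$.
\end{proof}

\subsection{Invariant polynomials}
\label{sub:poly}

Let $\OO_V \subset \CC$ be the subring generated by $|\CW(V)|^{-1}$ and the matrix entries of the elements of $\CW(V)$.
It contains $|V|^{-1}$, which is the square of an entry of $h_{1,1}$.
For a commutative $\OO_V$-algebra $k$, the group $\CW(V)$ acts on $k[x_v : v \in V]$ by transforming the variables $x_v$ like the vectors $b_v$.

\begin{theorem}[Weight Enumerator Conjecture]\label{thm:poly}
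Let $k$ be a commutative $\OO_V$-algebra, for example $k = \CC$.
The homogeneous $\CW(V)$-invariants of degree $N$ in $k [x_v : v \in V]$ are exactly the $k$-linear combinations of the complete weight enumerators of the Lagrangian codes in $V^N$.
\end{theorem}
\begin{proof}
The map $s : b_{(v_1 , \dots , v_N)} \mapsto x_{v_1} \cdots x_{v_N}$ is an equivariant surjection from $k [V^N]$ onto the homogeneous polynomials of degree $N$.
It sends $\fwe (C)$ to $\cwe (C)$, so that $\cwe(C)$ is invariant for Lagrangian $C$.
By \eqref{eq:tensor}, the ring $\OO_V$ is admissible for $V^N$.
Theorem \ref{thm:linear} shows that each column of $\EE_{V^N}$ is an $\OO_V$-linear combination of enumerators of Lagrangian codes.
If the polynomial $s(u)$ is invariant, then $s(u) = s ( \EE_{V^N} u )$ by \eqref{eq:tensor}.
This proves the theorem.
\end{proof}

The order of the group has to be inverted, as the following classical case shows.

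\begin{Example}\label{ex:modular}
For binary doubly-even self-dual codes the Clifford--Weil group has order $192$.
Its complex invariants of degree $24$ have the basis $W^3$, $\Delta$, where $W = x_0^8 + 14 x_0^4 x_1^4 + x_1^8$ and $\Delta = x_0^4 x_1^4 (x_0^4 - x_1^4)^4$ \cite{Gleason}.
A code of length $24$ with $A_4$ words of weight four has the enumerator $W^3 + (A_4 - 42) \Delta$.
By the classification \cite{PS}, $A_4 \in \{ 0,6,12,18,24,30,42,66 \}$.
Hence all the enumerators reduce to $W^3$ in characteristic $3$, and the invariant $\Delta$ is not in their span.
\end{Example}

For $g \geq 1$, the module $V^g$ is a representation of a form ring over $\Mat_g (R)$.
The Lagrangian codes in $(V^g)^N$ are the codes $C^g$ with $C \subset V^N$ Lagrangian \cite[Chapter 4]{NRS06}.
The Clifford--Weil group of this representation is denoted by $\CW_g (V)$, and $\cwe (C^g)$ is the genus $g$ weight enumerator of $C$.

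\begin{Corollary}
The complex polynomial invariants of $\CW_g (V)$ are spanned by the genus $g$ weight enumerators of Lagrangian codes.
For $g \geq 2$, consider the Siegel operator, which sends $x_{(v_1 , \dots , v_g)}$ to $x_{(v_1 , \dots , v_{g-1})}$ if $v_g = 0$ and to $0$ otherwise.
It maps the invariants of $\CW_g (V)$ onto those of $\CW_{g-1} (V)$.
\end{Corollary}
\begin{proof}
Apply Theorem \ref{thm:poly} to $V^g$ and $V^{g-1}$, and note that the Siegel operator sends $\cwe (C^g)$ to $\cwe (C^{g-1})$.
\end{proof}

\section{Intertwiners of Clifford--Weil representations}
\label{sec:app}

In this section we apply Theorem \ref{thm:linear} to the representations $\overline{V} \times V'$.
This describes all equivariant maps in terms of the integrals of section \ref{sec:int}.

\subsection{Fullness of the integral}

\begin{Defn}
A {\it Lagrangian relation} from $V$ to $V'$ is a Lagrangian code in $\overline{V} \times V'$.
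\end{Defn}

\begin{theorem}\label{thm:full}
Representations and Lagrangian relations form a category.
The assignment $V \mapsto \CC V$, $L \mapsto \int^L$ is a projective functor from this category to $\Gamma$-modules, with the scalars of Proposition \ref{prop:comp}.
For all $V$ and $V'$, the space $\Hom_\Gamma (\CC V , \CC V')$ is spanned by the integrals along the Lagrangian relations from $V$ to $V'$.
\end{theorem}
\begin{proof}
Identify $b_{(v,v')}$ with the matrix unit which sends $b_v$ to $b_{v'}$.
This gives an isomorphism of $\Gamma$-modules $\CC [ \overline{V} \times V' ] \cong \Hom_\CC (\CC V , \CC V')$.
By \eqref{eq:int}, it sends $\fwe (L)$ to $|L(0)| \int^L$.
Hence the last claim is Theorem \ref{thm:linear}.
By Corollary \ref{cor:lag}, a code $L \subset \overline{V} \times V'$ is Lagrangian if and only if $\int^L$ is equivariant.
In particular the diagonal is Lagrangian.
If $L$ and $L'$ are composable Lagrangian relations, then $\int^{L' \circ L}$ is equivariant by Proposition \ref{prop:comp}.
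Thus $L' \circ L$ is Lagrangian, and the first two claims follow.
\end{proof}

\begin{Lemma}\label{lem:goursat}
Let $L$ be a Lagrangian relation from $V$ to $V'$.
There are isotropic codes $C \subset V$, $C' \subset V'$ and an isomorphism of representations $\sigma : V_C \to V'_{C'}$ such that $\int^L = |C'|^{-1} \, i_{C'} \circ \sigma_\ast \circ \pi_C$.
\end{Lemma}
\begin{proof}
The codes $C = \{ v : (v,0) \in L \}$ and $C' = L(0)$ are isotropic.
Since $L = L^\perp$, we have $(\dom L)^\perp = C$, so that $\dom L = C^\perp$.
Likewise the image of $L$ in $V'$ is $(C')^\perp$.
Hence $L / (C \times C')$ is the graph of an $R$-linear bijection $\sigma : V_C \to V'_{C'}$.
It preserves the pairings and the quadratic maps because $L$ is isotropic.
The formula now follows from \eqref{eq:int}.
\end{proof}

\subsection{Howe duality}

\begin{Defn}
We put $\NN (V) = \bigcap_{C} \Ker \pi_C$, where $C$ runs over the nonzero isotropic codes of $V$.
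If there are none, then $\NN(V) = \CC V$.
We denote by $\mathrm{O}(V)$ the group of automorphisms of the representation $V$.
\end{Defn}

The actions of $\Gamma$ and $\mathrm{O}(V)$ on $\CC V$ commute, and both preserve $\NN(V)$.

\begin{theorem}\label{thm:howe}
Let $V$ and $V'$ be representations.
\begin{enumerate}
\item The space $\Hom_\Gamma (\NN(V) , \NN(V'))$ is spanned by the maps induced by the isomorphisms $V \to V'$. In particular it is zero if $V \not\cong V'$.
\item There is a decomposition $\NN (V) \cong \bigoplus_\tau \tau \otimes \eta (\tau)$. Here $\tau$ runs over a set of pairwise non-isomorphic irreducible representations of $\mathrm{O}(V)$, and the $\eta(\tau)$ are pairwise non-isomorphic irreducible representations of $\CW(V)$.
\item If $V$ is a cyclic $R$-module, then every irreducible representation of $\mathrm{O}(V)$ occurs in this decomposition.
\item Every irreducible $\Gamma$-submodule of $\CC V$ occurs in $\NN (V_C)$ for some isotropic code $C$, and it determines $V_C$ up to isomorphism.
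\end{enumerate}
\end{theorem}
\begin{proof}
(1) Extend an equivariant map $\NN(V) \to \NN(V')$ by zero on $\NN(V)^\perp$.
By Theorem \ref{thm:full} and Lemma \ref{lem:goursat}, the extension is a linear combination of maps $i_{C'} \sigma_\ast \pi_C$.
Restrict this combination to $\NN(V)$ and project it orthogonally to $\NN(V')$.
The terms with $C \neq 0$ vanish on $\NN(V)$.
The terms with $C' \neq 0$ vanish after the projection, since $i_{C'}$ is the adjoint of $\pi_{C'}$.
The remaining terms come from isomorphisms $V \to V'$.

(2) By (1), the group $\mathrm{O}(V)$ spans the commutant of $\CW(V)$ on $\NN(V)$.
The claim follows from the double centralizer theorem.

(3) Let $v$ generate $V$.
If $C \neq 0$, then $C^\perp$ is a proper submodule, so that $v \notin C^\perp$.
Hence $b_v \in \NN(V)$.
The group $\mathrm{O}(V)$ acts freely on $\Gen (V)$, and so $\NN(V)$ contains its regular representation.

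(4) We have $\CC V = \NN (V) \oplus \sum_{C \neq 0} i_C (\CC V_C)$ and $(V_C)_{D/C} = V_D$.
The existence follows by induction on $|V|$, and the uniqueness follows from (1).
\end{proof}

\begin{remark}
The module $V^g$ over $\Mat_g (R)$ is cyclic if and only if $V$ is generated by $g$ elements.
Over a field this is the stable range $\dim V \leq g$ of \cite{GH,MG}.
Parts (1), (2) and (4) need no such condition.
\end{remark}

\subsection{The Clifford commutant}

Let $A = \bigoplus_i \ZZ/d_i$ be the representation of Example \ref{ex:abelian}.
By {\it the Clifford group of $A$} we mean the group generated by the normalizer gates of \cite{VdN}.
These are the automorphisms of $A$, the quadratic phases $d_\phi$, and the Fourier transforms on the cyclic factors.

\begin{Corollary}\label{cor:clifford}
Let $A$ be a finite abelian group and $t \geq 1$.
Consider the algebra of operators on $(\CC A)^{\otimes t}$ which commute with $g^{\otimes t}$ for all $g$ in the Clifford group of $A$.
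It is spanned by the integrals $\int^L$, where $L \subset A^t \times A^t$ runs over the $\End (A)$-submodules of order $|A|^t$ such that
\begin{equation}\notag
\sum_{j=1}^t \phi (v_j) = \sum_{j=1}^t \phi (w_j) , \qquad \sum_{j=1}^t \beta (v_j , v'_j) = \sum_{j=1}^t \beta (w_j , w'_j)
\end{equation}
for all $(v,w) , (v',w') \in L$ and all quadratic maps $\phi$ on $A$.
These operators multiply according to Proposition \ref{prop:comp}.
\end{Corollary}
\begin{proof}
We first check that the Clifford group is $\CW(A)$.
The Fourier transform on a cyclic factor is $h_{\iota,\iota}$, where $\iota$ is the projection onto that factor.
Conversely, let $h_{\iota,y}$ be arbitrary.
By the Krull--Schmidt theorem, an automorphism of $A$ carries $\iota A$ and $(1-\iota) A$ to complementary sums of the given cyclic factors.
Two nonsingular pairings on a finite abelian group differ by an automorphism in one variable.
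Hence $h_{\iota,y}$ is a product of automorphisms and of Fourier transforms on cyclic factors.

The submodules in the statement are the Lagrangian relations from $A^t$ to itself.
The corollary is therefore Theorem \ref{thm:full} for $V = V' = A^t$.
\end{proof}

\appendix

\section{Modules over finite rings}
\label{sec:rings}

This appendix states the standard facts used above.
Throughout, $R$ is a finite ring and modules are finite left modules.

\begin{Lemma}\label{lem:bass}
If two elements $v,w$ of a module satisfy $Rv = Rw$, then $w = rv$ for a unit $r \in R$.
\end{Lemma}
\begin{proof}
We use Bass's lemma \cite[Lemma 6.4]{Bass}: if $I$ is a left ideal of a semilocal ring $R$ and $Ra + I = R$, then $a + I$ contains a unit.
Write $w = av$ and $v = bw$, and let $I$ be the annihilator of $v$.
Then $1 - ba \in I$, so that $Ra + I = R$.
Any unit in $a + I$ sends $v$ to $w$.
\end{proof}

\begin{Lemma}\label{lem:mu}
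Let $\mu$ be the M\"obius function of the submodule lattice of a module $C$.
If $C$ is not semisimple, then $\mu (0,C) = 0$.
If $C \cong \bigoplus_i S_i^{j_i}$ with pairwise non-isomorphic simple modules $S_i$, and $q_i = |\End_R (S_i)|$, then
\begin{equation}\notag
\mu (0,C) = \prod_i (-1)^{j_i} q_i^{j_i (j_i - 1)/2} .
\end{equation}
\end{Lemma}
\begin{proof}
In a finite lattice, the M\"obius function from the bottom to the top vanishes unless the top is a join of atoms.
This gives the first claim.
In the semisimple case the lattice is the product of the subspace lattices of the spaces $\FF_{q_i}^{j_i}$.
The M\"obius function is multiplicative, and its value for $\FF_q^j$ is $(-1)^j q^{j(j-1)/2}$.
See \cite[Sections 3.8--3.10]{Stanley} for these facts.
\end{proof}

Two idempotents $e,e' \in R$ are {\it equivalent} if $e = xy$ and $e' = yx$ for some $x \in eRe'$ and $y \in e'Re$.
This holds if and only if $Re \cong Re'$, and if and only if $eR \cong e'R$.
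Conjugate idempotents are equivalent.
Equivalence is preserved by anti-automorphisms and by orthogonal sums.

\begin{Lemma}\label{lem:idem}
Let $e \in R$ be a primitive idempotent.
\begin{enumerate}
\item In any decomposition of $1$ into orthogonal primitive idempotents, some summand is equivalent to $e$.
\item The module $Re$ has a unique simple quotient $S$, and every nonzero semisimple quotient of $Re$ is isomorphic to $S$.
\item A primitive idempotent $e'$ satisfies $e'S \neq 0$ if and only if it is equivalent to $e$.
\item If $U \cong S^j$ is cyclic, then $|eU| \leq |S|$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Parts (1)--(3) are the basic theory of semiperfect rings \cite[Sections 21--25]{Lam}.
For (4), write $\End_R (S) = \FF_q$ and $|S| = q^n$.
The quotient of $R$ by the annihilator of $S$ is $\Mat_n (\FF_q)$, which is isomorphic to $S^n$ as a left module.
Since $U$ is cyclic, it is a quotient of this module, and so $j \leq n$.
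On the other hand, $eS \cong \Hom_R (Re , S) \cong \End_R (S)$ has $q$ elements.
Hence $|eU| = q^j \leq q^n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BOZ}
E.~Bannai, M.~Oura and D.~Zhao.
The complex conjugate invariants of Clifford groups.
{\em Designs, Codes and Cryptography}, 89:341--350, 2021.

\bibitem{Bass}
H.~Bass.
$K$-theory and stable algebra.
{\em Publications Math\'ematiques de l'IH\'ES}, 22:5--60, 1964.

\bibitem{BELMO}
L.~Bittel, J.~Eisert, L.~Leone, A.~A.~Mele and S.~F.~E.~Oliviero.
A complete theory of the Clifford commutant.
arXiv preprint, 2025.

\bibitem{Gleason}
A.~M.~Gleason.
Weight polynomials of self-dual codes and the MacWilliams identities.
In {\em Actes du Congr\`es International des Math\'ematiciens (Nice, 1970)}, volume 3, pages 211--215. Gauthier-Villars, 1971.

\bibitem{GS}
M.~Greferath and S.~E.~Schmidt.
Finite-ring combinatorics and MacWilliams' equivalence theorem.
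{\em Journal of Combinatorial Theory, Series A}, 92:17--28, 2000.

\bibitem{GNW}
D.~Gross, S.~Nezami and M.~Walter.
Schur--Weyl duality for the Clifford group with applications: property testing, a robust Hudson theorem, and de Finetti representations.
{\em Communications in Mathematical Physics}, 385:1325--1393, 2021.

\bibitem{GNR}
A.~G\"unther, G.~Nebe and E.~M.~Rains.
Clifford--Weil groups of quotient representations.
{\em Albanian Journal of Mathematics}, 2:159--169, 2008.

\bibitem{GH}
S.~Gurevich and R.~Howe.
Small representations of finite classical groups.
In {\em Representation Theory, Number Theory, and Invariant Theory}, Progress in Mathematics 323, pages 209--234. Birkh\"auser, 2017.

\bibitem{KimInt}
M.~Kim.
Integrals along bimonoid homomorphisms.
{\em Applied Categorical Structures}, 2021.

\bibitem{KimTQFT}
M.~Kim.
A pair of homotopy-theoretic version of TQFT's induced by a Brown functor.
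arXiv:2006.10438, 2020.

\bibitem{Lam}
T.~Y.~Lam.
{\em A First Course in Noncommutative Rings}.
Second edition, Springer, 2001.

\bibitem{MG}
F.~Montealegre-Mora and D.~Gross.
Rank-deficient representations in the theta correspondence over finite fields arise from quantum codes.
{\em Representation Theory}, 25:193--223, 2021.

\bibitem{MS}
M.~K.-H.~M\"uller and N.~R.~Scheithauer.
The invariants of the Weil representation of $\mathrm{SL}_2(\mathbb{Z})$.
arXiv preprint, 2022.

\bibitem{NRS01}
G.~Nebe, E.~M.~Rains and N.~J.~A.~Sloane.
The invariants of the Clifford groups.
{\em Designs, Codes and Cryptography}, 24:99--121, 2001.

\bibitem{NRS04}
G.~Nebe, E.~M.~Rains and N.~J.~A.~Sloane.
Codes and invariant theory.
{\em Mathematische Nachrichten}, 274--275:104--116, 2004.

\bibitem{NRS06}
G.~Nebe, E.~M.~Rains and N.~J.~A.~Sloane.
{\em Self-Dual Codes and Invariant Theory}.
Algorithms and Computation in Mathematics 17. Springer, 2006.

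\bibitem{PS}
V.~Pless and N.~J.~A.~Sloane.
On the classification and enumeration of self-dual codes.
{\em Journal of Combinatorial Theory, Series A}, 18:313--335, 1975.

\bibitem{Runge}
B.~Runge.
Codes and Siegel modular forms.
{\em Discrete Mathematics}, 148:175--204, 1996.

\bibitem{Stanley}
R.~P.~Stanley.
{\em Enumerative Combinatorics}, volume 1.
Second edition, Cambridge University Press, 2012.

\bibitem{VdN}
M.~Van den Nest.
Efficient classical simulations of quantum Fourier transforms and normalizer circuits over Abelian groups.
{\em Quantum Information and Computation}, 13:1007--1037, 2013.

\end{thebibliography}

\end{document}
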